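\documentclass[english]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Ag}{\mathscr{A}_g}
\newcommand{\G}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathbf{C}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{introth}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

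\begin{document}

\title[Complete subvarieties and the ordinary locus]{Complete subvarieties meeting the ordinary locus of Siegel modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal dimension of a compact subvariety of $\Ag$ over the complex numbers was determined by Grushevsky, Mondello, Salvati Manni and Tsimerman. Their formula fails in characteristic $p$, where Oort's locus of $p$-rank zero is much larger.

We prove that the formula holds in every positive characteristic for complete subvarieties that meet the ordinary locus. The proof attaches a rank function to the Hodge classes on the Igusa tower of a subvariety. We show that this function is non-degenerate by studying it along Newton strata, and then compare it with the boundary.
\end{abstract}

\maketitle
\setcounter{section}{-1}\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

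Let $\Ag$ be the moduli space of principally polarized abelian varieties of dimension $g$. Van der Geer showed in \cite{vdG} that a complete subvariety of $\Ag$ has dimension at most $g(g-1)/2$. In characteristic $p$ this is attained by a closed Newton stratum, the locus of $p$-rank zero \cite{Oo74}. Over $\mathbb C$ it is not attained for $g\geq3$, by Keel and Sadun \cite{KeSa}. Grushevsky, Mondello, Salvati Manni and Tsimerman proved in \cite{GMST} that the exact maximum over $\mathbb C$ is
$$\beta(g)=\max\Big(g-1,\Big\lfloor\frac{\lfloor g/2\rfloor^2}{4}\Big\rfloor\Big).$$
Both complex proofs are analytic. We show that the whole difference between the two characteristics comes from the non-ordinary Newton strata.

\begin{introth}\label{A}
Over an algebraically closed field of any characteristic $p>0$, the maximal dimension of an irreducible complete subvariety of $\Ag$ meeting the ordinary locus is $\beta(g)$.
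\end{introth}

The main case is that of a subvariety with full monodromy in a non-compact PEL moduli space. We call such families standard (see \ref{standard} for the list). The prime $p$ is fixed while the endomorphism algebra is arbitrary, so we have to allow any ramification at $p$.

\begin{introth}\label{B}
A complete standard family of abelian varieties over $\Fb$ has fewer than $c$ moduli, where $c\leq g$ is the integer in \ref{standard}.
\end{introth}

The integer $c$ is the codimension of the boundary in the minimal compactification of the corresponding complex Shimura variety.

We work on the Igusa tower. For Newton strata, leaves and Igusa towers we refer to Oort \cite{Oo04} and Zhang \cite{Zh}. Every pair of lattices in the multiplicative parts of an ordinary abelian variety and of its dual defines an isogenous abelian variety, and hence a nef Hodge class. In section 2 we compare all these classes with one bilinear pairing, and obtain a submodular rank function. In section 3 we prove that the Hodge class of $A/\mu_{p^m}$ grows in as many directions as the endomorphisms allow. This replaces the Ax--Schanuel theorem used in \cite{GMST}. In section 4 we use the boundary and the Hodge index theorem to show that a complete family cannot grow in $c$ directions.

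Several ideas are borrowed. Measuring subvarieties by partial Frobenius maps is the method of Asvin G., He and Shankar on Hilbert modular surfaces \cite{AHS}. Our seminorm is a rate of logarithmic decay, as studied by Dwork--Sperber and Kramer-Miller \cite{KM}. Lemma \ref{ax} adapts the method of Ax \cite{Ax} (compare \cite{Ko}). The estimate in \ref{masssec} is modelled on the Chern--Levine--Nirenberg inequality. In \ref{compsec} we use Chai's local stabilizer principle \cite{Ch95}, and the final case analysis is parallel to that of \cite{GMST}.

\section{Preliminaries}

\subsection{Divisors and valuations}

Let $\kappa$ be an algebraically closed field of characteristic $p$, and let $K/\kappa$ be finitely generated of transcendence degree $d$. A \emph{model} is a normal projective variety whose function field is a finite extension of $K$ in $\Kb$. A \emph{divisor} is a $\Q$-Cartier divisor on some model, up to pull back. A \emph{valuation} is a real valuation of $\Kb$ trivial on $\kappa$.

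We regard a divisor as a function on valuations, so that $E\leq E'$ means that $E'-E$ is effective. The maximum of two divisors is a divisor, which is nef if both are. Intersection numbers and volumes are computed on any model and divided by its degree over $K$. They are Galois invariant, and products of nef divisors are monotone. We write $x\ll y$ for $x\leq Cy$ with $C$ constant, and $x\asymp y$ for $x\ll y\ll x$.

\begin{lemma}\label{HI}
Let $d=k+1\geq2$, and let $M$, $N$, $H+E$ and $H-E$ be nef. Assume that $M^iN^{k+1-i}\leq s$ and $M^iN^{k-1-i}H^2\leq t$ for all $i$. Put $a_i=M^iN^{k-i}H$ and $e_i=M^iN^{k-i}E$. Then
$$|a_ie_{i+1}-a_{i+1}e_i|\leq2\sqrt{a_ia_{i+1}st}.$$
\end{lemma}
\begin{proof}
By continuity we may take $M,N,H$ ample on a model. By the Hodge index theorem, the form $\langle x,y\rangle=xyM^iN^{k-1-i}$ is negative semi-definite on $H^\perp$. The class $z=a_iM-a_{i+1}N$ lies in $H^\perp$, and $\langle z,z\rangle\geq-2a_ia_{i+1}s$. As $H\pm E$ are nef, the projection $E'$ of $E$ to $H^\perp$ has $\langle E',E'\rangle\geq-2t$. Apply the Cauchy--Schwarz inequality to $z$ and $E'$.
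\end{proof}

\subsection{Hodge classes and isogenies}

An abelian variety $A/\Kb$ of dimension $g$ extends to a semi-abelian scheme on a model. Its Hodge class $\lambda(A)$ is nef, and the numerical dimension $d(A)$ of $\lambda(A)$ is the number of moduli of $A$ (see \cite{FC}, Chapter V). We say that $A$ has \emph{maximal variation} if $d(A)=d$, and is \emph{complete} if it has good reduction at every valuation. If both hold, then after a finite extension of $K$ it is an abelian scheme over a normal projective variety $S$ with function field $K$, and $\lambda(A)$ is ample on $S$.

Let $A$ be ordinary. The divisor $h(A)$ of its Hasse invariant has class $(p-1)\lambda(A)$, and $h(A)=h(A^\vee)$. Put
$$\Lambda=\Hom(\mu_{p^\infty},A),\quad\Lambda'=\Hom(\mu_{p^\infty},A^\vee),\quad V=\Lambda[1/p],\quad V'=\Lambda'[1/p].$$
Lattices $\Lambda_1\subset V$ and $\Lambda_1'\subset V'$ define an abelian variety $A_{\Lambda_1,\Lambda'_1}$ isogenous to $A$. A primitive $v\in\Lambda$ defines subgroups $\mu_{p^m}(v)\subset A$, with quotients $A_{\Lambda+\Z_pp^{-m}v,\Lambda'}$. For a valuation $\nu$, let $V_\nu\subset V$ and $V'_\nu\subset V'$ be spanned by the homomorphisms that extend over the valuation ring.

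Now let $A$ be arbitrary, and let $J\subset A$ be isomorphic to $\mu_p$. On a suitable model $\mathrm{Lie}\,J$ extends to a line subbundle of $\mathrm{Lie}\,A$. Let $\Delta(J)$ be the divisor of zeros of its $p$-th power map. For $J\cong\mu_{p^m}$, let $\Delta(J)$ be the sum of these divisors over the $m$ successive quotients. Then $\Delta(J)(\nu)=0$ if and only if the closure of $J$ at $\nu$ is multiplicative.

\begin{lemma}\label{step}
We have $\lambda(A/J)=\lambda(A)+\Delta(J)$. If $A$ is ordinary, then $h(A/J)=h(A)+(p-1)\Delta(J)\leq p^mh(A)$.
\end{lemma}
\begin{proof}
We may take $m=1$. The Frobenius kernel of $A/J$ is an extension of $J^{(p)}$ by $A[F]/J$. Take determinants of the Lie algebras and of their $p$-th power maps.
\end{proof}

\subsection{Monodromy}

Let $\kappa=\Fb$ and let $A$ be ordinary. Spread $A$ out to an ordinary abelian scheme over a smooth variety over a finite field. Let $\HH$ be its overconvergent $F$-isocrystal with coefficients in $\overline{\Q}_p$. After a finite \'etale cover, its arithmetic monodromy group $G^a$ is connected reductive, and the derived group $G$ is the geometric monodromy group. The slope cocharacter of $G^a$ has weights $0$ and $1$ on $\HH$. Let $U_G$ be the unipotent radical of the parabolic subgroup it defines.

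\begin{theorem}\label{mono}\

(1) $\End_{G^a}(\HH)=\End(A)\otimes\overline{\Q}_p$.

(2) Let $F\subset\End(A)_\Q$ be a field. The eigenspaces of $F$ in $\HH$ and in the $\ell$-adic cohomology have isomorphic connected monodromy groups and tautological representations, once the algebraically closed coefficient fields are identified.

(3) The semisimple part of some Frobenius element generates a Zariski dense subgroup of a maximal torus of $G^a$.

(4) The Lie algebra of the image of $\mathrm{Gal}(K^{\mathrm{sep}}/K)$ in $\mathrm{GL}(V)$ contains, over $\overline\Q_p$, the image of the derived algebra of the centralizer of the slope cocharacter.

(5) The smallest formal subtorus of the Serre--Tate torus containing the image of the formal neighbourhood of a closed point has dimension $\dim U_G$. In particular $d(A)\leq\dim U_G$.
\end{theorem}
\begin{proof}
Statement (1) is \cite{dJ} Theorem 2.6, and (2) and (3) are proved in \cite{DA20}. Statement (4) follows from \cite{DA23} Theorem 1.1.1, as a Lie algebra contains the derived algebra of its algebraic hull. Statement (5) follows from the same theorem and \cite{Ch03}; see also \cite{DvH} Theorem II.
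\end{proof}

\subsection{Standard families}\label{stdsec}

Let $A$ be ordinary and polarized, and let $B\subset\End(A)_\Q$ be a division algebra stable under the Rosati involution $*$. Let $F$ be its centre, $F_0$ the maximal totally real subfield of $F$, and $e=[F_0:\Q]$.

\begin{definition}\label{standard}
For $\kappa=\Fb$, we call $(A,B)$ \emph{standard} if $G$ is the derived group of the connected centralizer of $B$ in $\Sp(\HH)$, the slope cocharacter is non-trivial in each simple adjoint factor, and we are in one of the following cases.
$$\begin{array}{llllll}
&B&g&n&G&c\\
\mathrm{I}&\text{totally real field}&en&n\geq1&\Sp_{2n}^e&en\\
\mathrm{II}&\text{totally indefinite quaternion}&2en&n\geq2&\Sp_{2n}^e&e(2n-1)\\
\mathrm{III}&\text{totally definite quaternion}&2en&n\geq5&\SO_{2n}^e&e(2n-3)\\
\mathrm{IV}&\text{CM field}&en&n\geq3&\SL_n^e&e(n-1)
\end{array}$$
\end{definition}

Let $(A,B)$ be standard and put $B_p=B\otimes\Q_p$. By \ref{mono} (4), the Galois image contains an open subgroup of $\SL_{B_p}(V)$. Identify $V'=V$ by the polarization, and put
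$$U=U(V)=(V\otimes_{\Q_p}V)/\langle bv\otimes w-v\otimes b^*w,\ v\otimes w-w\otimes v\rangle.$$
Then $\dim U=\dim U_G$, and $U=\bigoplus U_i$ over the places $i$ of $F_0$ above $p$.

There are $v\in V$ with $B_pv$ free of rank one. The \emph{row} of such a $v$ is the image $R=vV\subset U$. It depends only on $B_pv$. If $V=B_pv\oplus V^\circ$, then
$$U=R\oplus U(V^\circ),\qquad R=R^0\oplus vV^\circ,\qquad R^0=U(B_pv),\qquad vV^\circ\cong V^\circ.$$
One checks in each case that $\dim R=c$. So $c_0=\dim R^0$ satisfies $c-c_0=g-\dim_\Q B$.

Consider the moduli scheme of abelian varieties with a polarization of given degree, a compatible action of an order $\OO_B\subset B$, and a prime to $p$ level structure. By Serre--Tate theory its reduced ordinary locus is smooth, and its formal neighbourhoods are formal tori. We call its connected components \emph{PEL components}. The one containing $A$ has dimension $\dim U$.

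Over the perfection of a PEL component, an isogeny is a choice of lattices in \'etale local systems, and so extends from a point to a connected finite \'etale cover. Hence, if one geometric point of a component $T$ is isogenous to a point of a component $T'$, compatibly with $B$ and the polarizations, then so is every geometric point of $T$. We then call $T$ and $T'$ \emph{isogenous}.

\section{Periods and numerical ranks}

In this section $\kappa$ is arbitrary, $A$ is ordinary and $h=h(A)$.

\subsection{The period pairing}

Let $(\CC,\nu)$ be a complete algebraically closed valued field of characteristic $p$, with valuation ring $\OO$. Let $\sigma$ be the Frobenius of $W(\CC)$. For $y=\sum p^j[y_j]\in W(\CC)$ put
$$w_i(y)=\max(0,-\nu(y_0),\dots,-\nu(y_i)),\qquad\|y\|=\limsup_ip^{-i}w_i(y).$$
We have $w_i(y+z)\leq\max(w_i(y),w_i(z))$ and $w_i(yz)\leq\max_j(w_j(y)+w_{i-j}(z))$. So any bound $w_i\leq s(p^i-1)+ai$ defines a $p$-adically closed subring. It follows that
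$$W^\dagger=\{y:w_i(y)=O(i)\}\quad\text{and}\quad W_s=\{y:\|y\|\leq s\}$$
are discrete valuation rings with uniformizer $p$ and residue field $\CC$. Moreover $\|\cdot\|$ extends to $W(\CC)[1/p]/W^\dagger[1/p]$, with $\|py\|=\|y\|/p$.

Let $A$ be an ordinary abelian variety over $\CC$. Let $\G/\OO$ be the $p$-divisible group of the abelian part of its Raynaud extension, and let $M$ be its contravariant Dieudonn\'e module over $W(\OO)$. Write $M\otimes W(\CC)=M_0\oplus M_1$ for the slope decomposition. An element $v\in\Lambda$ gives a functional $v:M_0\oplus M_1\to W(\CC)$ which kills $M_0$ and satisfies $v(Fx)=p\sigma(v(x))$. An element $w\in\Lambda'$ gives an $F$-invariant vector $w\in M_0$.

Homomorphisms $\Q_p/\Z_p\to\G_\CC$ and $\G_\CC\to\mu_{p^\infty}$ extend over $\OO$. Hence $M_1$ has a basis in $M$ on which $F=p$, and each $w$ is congruent modulo $M_1$ to some $\widetilde w\in M\otimes W^\dagger$. We define the \emph{period}
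$$q(v,w)=v(\widetilde w)\in W(\CC)/W^\dagger.$$
This gives a $\Q_p$-linear map on $V\otimes V'$. It is additive for products of abelian varieties, and $q(fv,w)=q(v,f^\vee w)$ for homomorphisms $f$.

A polarization makes $q$ symmetric. Indeed, let $\psi$ be its alternating form on $M$. Both $M_0$ and $M_1$ are isotropic, so
$$0=\psi(w_1-\widetilde w_1,w_2-\widetilde w_2)\equiv\psi(w_2,\widetilde w_1)-\psi(w_1,\widetilde w_2)\mod W^\dagger.$$
For a finitely generated $\Z_p$-module $\Xi\subset V\otimes V'$, put $\|\Xi\|=\max_{x\in\Xi}\|q(x)\|$.

\begin{proposition}\label{norm}
For $v\in\Lambda$ primitive we have $\Delta(\mu_p(v))\leq(p-1)\|v\otimes\Lambda'\|$. Moreover
$$\frac{h}{g(p-1)}\leq\|\Lambda\otimes\Lambda'\|\leq3h.$$
The same holds for a direct summand of $A[p^\infty]$ when $A$ has good reduction.
\end{proposition}
\begin{proof}
The tangent vector $dv$ is fixed by the $p$-th power map, so it has a pole of order $\Delta(\mu_p(v))/(p-1)$. Dividing by the torus does not change this order. Hence some $x\in M$ has $w_0(v(x))\geq\Delta(\mu_p(v))/(p-1)$. Now $w_m(v(F^mx))=p^mw_0(v(x))$, and $F^mx$ is a $W(\OO)$-linear combination of a fixed basis $x_j$ of $M$. Therefore
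$$\|v\otimes\Lambda'\|=\max_j\|v(x_j)\|\geq w_0(v(x)).$$
For a basis $v_j$ of $\Lambda$, the wedge of the $dv_j$ has a pole of order $h/(p-1)$. This gives the lower bound.

For the upper bound, choose a normal decomposition of $M$ and write $F=\left(\begin{smallmatrix}a&pb\\a'&pb'\end{smallmatrix}\right)\sigma$. Then $\det a\equiv[\varpi]$ modulo $p$, with $\nu(\varpi)=h$. The module $M_0$ is the graph of the matrix $x$ obtained by iterating
$$x\mapsto(a'+pb'\sigma x)(a+pb\,\sigma x)^{-1}.$$
Let $P$ be the ring defined by $w_i\leq3h(p^i-1)$. Then $a^{-1}$ has entries in $[\varpi]^{-1}P$. Also $p[\varpi]^{-p-1}\sigma(P)\subset P$, because $p+1\leq3(p-1)$. So the iteration preserves matrices over $[\varpi]^{-1}P$. Thus the slope decomposition is defined over $W_{3h}$, and so is each $v\in\Lambda$.
\end{proof}

\subsection{The rank function}

We return to $A/\Kb$, and view $\|\Xi\|$ as a function on valuations.

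\begin{lemma}\label{approx}
There is $C=C(g,p)$ with the following property. For every $\Xi$ and $\varepsilon>0$ there is a positive combination $N_\varepsilon$ of Hasse divisors of abelian varieties isogenous to $A^g$ with
$$\|\Xi\|\leq N_\varepsilon\leq C\|\Xi\|+\varepsilon h.$$
\end{lemma}
\begin{proof}
As $\Xi$ has at most $g^2$ generators, we may assume that it is generated by $\sum_{i=1}^gv_i\otimes w_i$. After scaling, $v=(v_i)\in\Lambda^g$ and $w=(w_i)\in\Lambda'^g$ are primitive. Apply \ref{norm}, for $m$ large, to the abelian variety $A_m$ isogenous to $A^g$ with lattices $\Z_pv+p^m\Lambda^g$ and $\Z_pw+p^m\Lambda'^g$.
\end{proof}

Fix an ample $H$ on a model. Let $[\Xi_1\cdots\Xi_j]$ be the infimum of $N_1\cdots N_jH^{d-j}$ over nef divisors $N_i\geq\|\Xi_i\|$. Up to a bounded factor, it is computed by the divisors of \ref{approx} as $\varepsilon\to0$.

\begin{definition}
The \emph{rank} $\rk Y$ of a subspace $Y\subset V\otimes V'$ is the largest $j\leq d$ with $[\Xi^j]>0$, where $\Xi$ is any lattice in $Y$.
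\end{definition}

The rank is invariant under the Galois group and under isogenies, and $\rk(V\otimes V')=d(A)$. In the situation of \ref{stdsec} it is defined for subspaces of $U$. For $d\geq2$, pass to a generic hyperplane section of a model, over a larger $\kappa$. By Bertini's theorem this preserves the Galois image, and so it replaces $\rk$ by $\min(\rk,d-1)$.

\begin{proposition}\label{rank}\

(1) The function $\rk$ is submodular. For lattices $\Xi_i\subset Y_i$, we have $[\Xi_1^{a_1}\cdots\Xi_s^{a_s}]>0$ if and only if $\sum_{i\in I}a_i\leq\rk(\sum_{i\in I}Y_i)$ for all $I$.

(2) A positive $[\Xi_1\cdots\Xi_j]$ stays bounded away from $0$ when generators of the $\Xi_i$ are moved slightly. In particular $\rk$ is lower semi-continuous on each Grassmannian.

(3) $\rk Y\leq\dim Y$.
\end{proposition}
\begin{proof}
By \cite{BH}, volume polynomials of nef divisors are Lorentzian, so are their limits, and the support of a Lorentzian polynomial is the set of bases of a discrete polymatroid. Apply this to a limit of $(x_0H+\sum x_iN_{i,\varepsilon})^d$. Since $\sum\|\Xi_i\|\asymp\|\sum\Xi_i\|$, we get (1).

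For (2), if generators of $\Xi$ and $\Xi'$ agree modulo $p^m\Lambda\otimes\Lambda'$, then $\|\Xi\|\leq\|\Xi'\|+3p^{-m}h$.

For (3) we may assume, by (1), that $\dim Y=1$. Take $A_m$ as in the proof of \ref{approx}. Its first lattice has a basis consisting of vectors in $p^m\Lambda^g$, followed by $v$. The corresponding flag in the Frobenius kernel filters the Hodge bundle, on a suitable model, with graded classes $\xi_j$. By \ref{step}, each $(p-1)\xi_j$ is a difference of two nef classes which are $O(h)$. By \ref{norm}, all but the last $\xi_j$ are represented by effective divisors which are $O(p^{-m}h)$. So
$$\big(\lambda(A_m)^2-\textstyle\sum\xi_j^2\big)H^{d-2}=O(p^{-m}),$$
and likewise for $A_m^\vee$. The two sums $\sum\xi_j^2$ add up to zero, by Mumford's relation \cite{EV} for the principally polarized variety $(A_m\times A_m^\vee)^4$. Hence $\lambda(A_m)^2H^{d-2}\to0$.
\end{proof}

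We put $\delta(Y)=\dim Y-\rk Y$. This function is non-negative, increasing and supermodular.

\section{Non-degeneracy of rows}

The goal of this section is the following result.

\subsection{The statement and partial Hodge classes}

\begin{theorem}\label{row}
Let $(A,B)$ be standard, complete and of maximal variation. Then every row has rank $\min(d,c)$.
\end{theorem}

We first treat the subspaces $U_I=\bigoplus_{i\in I}U_i$, for a set $I$ of places of $F_0$ above $p$. After an isogeny, $\OO_{F_0}$ acts on $A$ and the polarization has degree prime to $p$. Let $\G$ be the $I$-part of $A[p^\infty]$, and let $\eta\in S(\Kb)$ be the geometric generic point of the base. The Serre--Tate coordinates of $\G$ give a map $\pi:\widehat S_\eta\to\widehat T$ to a formal torus of dimension $\dim U_I$. Let $d_I$ be the dimension of $\pi^{-1}(1)$.

\begin{lemma}\label{formal}
We have $d_I\geq d-\rk U_I$.
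\end{lemma}
\begin{proof}
The Hodge class $\lambda_I$ of $\G$ is nef, being the limit of $p^{-j}\lambda(A/\G[F^j])$. By \ref{norm} its numerical dimension is $k=\rk U_I$. Assume $k<d$.

Let $Z$ be a connected component of a non-empty closed Ekedahl--Oort stratum of $\G$ on $S$. By \cite{GK}, the closure of each stratum carries a section of a power of $\lambda_I$ whose non-vanishing locus is the stratum. So $\lambda_I$ is torsion on $Z$, and
\begin{equation}\label{loj}
\lambda_I\cdot X\gg\deg(X\times_SZ)
\end{equation}
for all smooth projective curves $X\to S$ not mapping into $Z$.

For $j$ divisible by the narrow class number of $F_0$, the abelian schemes $A/\G[F^j]$ have $\OO_{F_0}$-linear polarizations of a fixed degree. Their classifying maps on $Z$ have bounded degree and are defined over a fixed finite field, so two of them coincide. Replacing $A$ by one of them changes neither $k$ nor $d_I$. So we may assume that $\G|_Z$ is isomorphic to a Frobenius twist of itself. By Lang's theorem, applied to the Hopf algebras of the $\G[p^m]$, it becomes a constant group $\G_0$ on a profinite \'etale Galois cover of $Z$. If $Z=S$, then $d_I=d$. Assume $Z\neq S$.

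Let $(P,\mathfrak m)$ be the deformation ring of $\G_0$ over $\kappa$. The cover extends to the formal neighbourhood of $Z$, and $P$ maps equivariantly to its functions. A Galois stable open ideal $\mathfrak b\subset\mathfrak m$ therefore generates an ideal on $S$, whose zero set is $Z$. Let $E$ be its divisor. The Galois group acts on $\mathfrak b/\mathfrak{mb}$ through a finite quotient, so $-E$ is globally generated on a finite \'etale cover of the reduced preimage of $Z$. Together with \eqref{loj}, this shows that $N=a\lambda_I-E$ is nef for $a$ large. Then
$$N^kEH^{d-k-1}\leq(a\lambda_I)^{k+1}H^{d-k-1}=0.$$
So $-E$ has numerical dimension less than $k$ on every prime divisor $D$ over $Z$.

Fix such a $D$. Let $\widehat K$ be the completed maximal unramified extension of $K$ at $D$, and let $K_0\subset\widehat K$ be the closed subfield generated by the image of $P$. Take $f_0,\dots,f_s\in P$ of the same finite positive order along $D$. Let $\mathfrak b$ be the product of the Galois conjugates of $\{f:\ord_Df\geq\ord_Df_0\}$. The residues of the $f_i/f_0$ are ratios of sections of $-E$ on a finite cover of $D$. Hence the residue field of $K_0$ has transcendence degree less than $k$, and $[K_0:K_0^p]\leq p^k$.

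The group $\G_{\widehat K}$ descends to $K_0$. So the deformation of $\G$ over the Frobenius neighbourhood $\widehat K\otimes_{\widehat K^{p^j}}\widehat K$ of the generic point is trivial over the quotient $\widehat K\otimes_{K_0\widehat K^{p^j}}\widehat K$. This quotient has length at least $p^{j(d-k)}$ for all $j$. Thus $d_I\geq d-k$.
\end{proof}

\begin{lemma}\label{ax}
For any standard $(A,B)$ of maximal variation, complete or not, $d_I=\max(0,d-\dim U_I)$.
\end{lemma}
\begin{proof}
The inequality $\geq$ is clear. Assume $d_I>0$, and argue by induction on $d$. Let $Y\subset\widehat T_{\Kb}$ be the smallest closed formal subscheme through which $\pi$ factors.

An arc $x\in\widehat S_\eta(\Kb[[\tau]])$ is again a generic point of $S$. It defines an embedding $\iota$ of $\Kb$ in an algebraic closure of $\Kb((\tau))$. The Serre--Tate coordinates centred at $x$ are $\pi/\pi(x)$. Substituting in the equations of $Y$ gives
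\begin{equation}\label{transl}
f(\pi(x)z)=0\quad\text{on }\iota(Y),\text{ for every }f\text{ vanishing on }Y.
\end{equation}
If $\pi(x)=1$, this says $\iota(Y)\subset Y$. Equality holds, because the Hilbert functions agree.

Suppose that $Y$ is not defined over $\kappa$. The algebraic closure of its field of definition is Galois stable, so it contains a non-constant $\varphi\in K$. By the above, $\varphi$ is constant on all arcs in $\pi^{-1}(1)$. Let $S'$ be a component of a general fibre of $\varphi$. By semi-continuity, $d_I(S')\geq d_I$. The $\ell$-adic monodromy group of $S'$ is normal in that of $S$, by Pink's specialization theorem (\cite{KS}, 9.3). It is non-trivial by \ref{mono} (5), so it is everything by \ref{mono} (2). By induction $d_I(S')=d-1-\dim U_I<d_I$, a contradiction.

So $\iota(Y)=Y$ for all arcs, and \eqref{transl} shows that $Y$ is a subgroup. It is reduced, hence a subtorus. A character trivial on $Y$ gives a Serre--Tate class which is infinitely $p$-divisible over $K^{\mathrm{sep}}$, and hence trivial at closed points. By \ref{mono} (5), $Y=\widehat T$.

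Cut $\widehat S_\eta$ by $d_I$ functions that form a system of parameters on $\pi^{-1}(1)$. The resulting slice is finite over $\widehat T$, of dimension $d-d_I$. For any arc $x$, the subscheme $\{\pi=\pi(x)\}$ of $\widehat S_\eta\widehat\times\operatorname{Spf}\Kb[[\tau]]$ has dimension at least $d_I+1$. So it meets the slice outside $\tau=0$. Hence $\pi$ factors through the image of the slice, and $\dim U_I\leq d-d_I$.
\end{proof}

The two lemmas give
\begin{equation}\label{places}
\rk U_I=\min(d,\dim U_I).
\end{equation}

\subsection{An estimate along Newton strata}

From here until \ref{endsec}, $\kappa$ is arbitrary.

\begin{lemma}\label{newton}
Let $D$ be a projective variety of dimension $k$. Let $A/D$ be an abelian scheme with $\lambda(A)$ ample, a polarization of degree prime to $p$, and generic $p$-rank $g-r$, where $0<r<g$. Over $\overline{\kappa(D)}$ put $A^{[l]}=A/A[p^l]^0$. Then for $l\geq0$, $m>rl$ and $0\leq j\leq k$,
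$$\sum_{\mu_{p^m}\cong J\subset A^{[l]}}\lambda(A^{[l]}/J)^j\lambda(A)^{k-j}\ll p^{m(g-1+j)+l(j-r)}.$$
\end{lemma}
\begin{proof}
Let $L$ be an imaginary quadratic field in which $p=\mathfrak p\overline{\mathfrak p}$ splits. After a finite cover, $A\otimes\OO_L$ defines a finite map from $D$ onto a subvariety $Z_2$ of a unitary moduli scheme of signature $(g,g)$. Let $\mathcal A$ be the universal abelian scheme, and put $\G=\mathcal A[\mathfrak p^\infty]$. The deformations of $\mathcal A$ are those of $\G$, and $\G|_D=A[p^\infty]$. For a subvariety $Z$ put
$$s_Z(m,l)=\sum_J\lambda(\mathcal A_{J,l})^j\lambda(\mathcal A)^{\dim Z-j},$$
computed over $\kappa(Z)$. Here $J\cong\mu_{p^m}$ runs over the subgroups of $\G/\G[p^l]^0$, and $\mathcal A_{J,l}=(\mathcal A/\G[p^l]^0)/J$. It suffices to bound $s_{Z_2}(m,l)$.

Let $Z'\subset Z$, and assume that $l=0$ or that $\G$ has the same generic \'etale rank on both. We claim that $s_{Z'}\ll s_Z$, uniformly in $m$ and $l$. We may assume that $Z'$ is a divisor, contained in the zero locus of a section of a power of $\lambda(\mathcal A)$. Multiplicative subgroups are parametrized by an \'etale scheme. So each $J$ over $Z'$ lifts uniquely, and the claim follows from nefness.

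By Oort's proof of Grothendieck's conjecture \cite{Oo01}, a $p$-divisible group deforms to one with any lower Newton polygon with the same end points. The positive slopes of $\G$ on $Z_2$ are at least $1/(r+1)$. So there are subvarieties $Z_2\subset Z_1\subset Z_0$ as follows. On $Z_0$ the group $\G$ is generically ordinary. On $Z_1$ it has \'etale rank $g-r$, multiplicative rank $g-1$, and a remaining part of dimension $1$ and height $r+1$.

On $Z_0$ we have $\lambda(\mathcal A_{J,0})\leq p^m\lambda(\mathcal A)$ by \ref{step}. So
$$s_{Z_1}(m,0)\ll s_{Z_0}(m,0)\ll p^{m(g-1+j)}.$$
On $Z_1$ put $a=(r+1)l$. The kernels of $p^l$ and $F^a$ agree on the part of height $r+1$. Let $J'\subset\G$ be the subgroup of order $p^{m-rl}$ with the same cocharacter as $J$. Then $\mathcal A_{J,l}$ has an isogeny with multiplicative kernel to the quotient of $\mathcal A_{J',0}$ by the $\mathfrak p$-part of $\ker F^a$. The Hodge class of the $\overline{\mathfrak p}$-part is nef, as in \ref{formal}. Hence $p^a\lambda(\mathcal A_{J',0})-\lambda(\mathcal A_{J,l})$ is pseudo-effective. Each $J'$ comes from $p^{(g-2)rl}$ groups $J$. Therefore
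$$s_{Z_2}(m,l)\ll s_{Z_1}(m,l)\ll p^{aj+(g-2)rl+(m-rl)(g-1+j)}=p^{m(g-1+j)+l(j-r)}.\qedhere$$
\end{proof}

\subsection{Limit classes}\label{limsec}

Let $A/S$ be complete and generically ordinary, with $\lambda(A)$ ample and a polarization of degree prime to $p$. Let $d=k+1\geq2$. Let $\Omega\subset\Lambda$ be a non-empty compact open set of primitive vectors with $\rk(v\otimes V')=k$ for all $v\in\Omega$.

For $v\in\Omega$ and a lattice $\Lambda''\subset V'$, put $A''=A_{\Lambda,\Lambda''}$. Let $\Delta_m$ be the divisor $\Delta(\mu_{p^m}(v))$ of $A''$, and put
$$u_m=p^{-m}h(A''/\mu_{p^m}(v))=p^{-m}\big(h(A'')+(p-1)\Delta_m\big).$$
The $u_m$ are nef and decreasing. By \ref{norm}, for all $m$ and $m'$,
\begin{equation}\label{um}
u_m\asymp\|v\otimes\Lambda''\|+p^{-m}h(A''),\qquad\Delta_m\leq p^m\|v\otimes\Lambda''\|\leq3p^mu_{m'}.
\end{equation}
So $u_m^{k+1}\to0$, while $u_m^kh$ is bounded away from $0$. For a divisor $E$ put
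$$\alpha_{v,\Lambda''}(E)=\lim_mu_m^kE,$$
along a fixed non-principal ultrafilter. We write $\alpha_v=\alpha_{v,\Lambda'}$.

\begin{lemma}\label{alpha}\

(1) The functional $\alpha_{v,\Lambda''}$ is a positive multiple of $\alpha_v$.

(2) The number $\alpha_v(E)$ depends only on the values of $E$ at the valuations lying over prime divisors of $S$.
\end{lemma}
\begin{proof}
For (1), apply \ref{HI} to the two sequences $u_m$. Then $s\to0$, $t$ is bounded, and the $a_i$ are bounded above and away from $0$.

For (2), let $E$ vanish at those valuations, and suppose $\alpha_v(E)>0$. Choose $a>0$ with $\alpha_v(E-ah)>0$. By Siu's inequality there is $\varepsilon>0$ such that $u_m+\varepsilon(E-ah)$ is big for infinitely many $m$. Fix such an $m$ with $a'=\varepsilon a-p^{-m}>0$, and a principal $\Q$-divisor $P$ with $P+u_m+\varepsilon(E-ah)\geq0$.

The valuations with $\Delta_m=0$ are those centred on the \'etale $S$-scheme of multiplicative subgroups of $A$. This scheme is normal, and $P\geq a'h$ over its prime divisors. So $P\geq a'h$ wherever $\Delta_m=0$. Hence $P-a'h+C\Delta_m$ is effective for $C$ large. But $\alpha_v(\Delta_m)=0$ by \eqref{um}, and $\alpha_v(h)>0$. This is a contradiction. The same applies to $-E$.
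\end{proof}

\subsection{The mass along a divisor}\label{masssec}

We first show that subgroups extend over discs.

\begin{lemma}\label{disc}
Let $A$ be an abelian scheme with good reduction on the disc $\nu(z)>\rho$ over $\CC$. Let $J\cong\mu_{p^m}$ be a subgroup of the fibre at $z=0$. Then $J$ extends over the disc $\nu(z)>\rho+2\Delta(J)$, and $\Delta(J)$ is constant there.
\end{lemma}
\begin{proof}
By induction we may take $m=1$. Work over the integral models of closed subdiscs. Write the $p$-th power map of $\mathrm{Lie}\,A$ as $x\mapsto a(z)x^{(p)}$, in an integral basis whose first vector spans $\mathrm{Lie}\,J$ at $z=0$. Then $\nu(a_{11}(0))=\Delta$ and $a_{21}(0)=0$, in block notation. The line spanned by $(1,y)$ is stable when
$$y=(a_{21}+a_{22}y^{(p)})/(a_{11}+a_{12}y^{(p)}).$$
Let $s>2\Delta$. Over $\nu(z)>\rho+s$, the right side is a contraction of the ball $\nu(y)\geq s-\Delta$, and its denominator has valuation $\Delta$.
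\end{proof}

Keep the notation of \ref{limsec}, and fix $l\geq0$. Let $D_0\subset S$ be a component of $h$, of generic $p$-rank $g-r$. Each valuation $\nu$ over $D_0$ defines the lattice
$$\Lambda''_\nu=\Lambda'+p^{-l}(\Lambda'\cap V'_\nu).$$
We partition the valuations over $D_0$ into finitely many \emph{classes} according to this lattice. For a class $D$, write $\Lambda''_D$ and $r_D$ for its lattice and its $r$.

Let $K_D$ be the field of definition of $\Lambda''_D$. The decomposition group of $\nu$ fixes $\Lambda''_\nu$. So the class $D$ consists of the valuations over one prime divisor of the normalization of $S$ in $K_D$. We call this divisor $D$ as well. It is unramified and birational over $D_0$. By \ref{alpha} (2), the number $\alpha_{v,\Lambda''}(D)$ is well defined.

\begin{proposition}\label{mass}\

(1) We have $\alpha_v(D)\geq0$, with equality unless $v\in V_\nu$ for some $\nu$ in $D$.

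(2) There is a constant $C$, independent of $l$, such that
$$\inf_{v\in\Omega}\ \sum_Dp^{-l(k-r_D)}\alpha_{v,\Lambda''_D}(D)\leq C.$$
The sum is over all classes of all components of $h$.
\end{proposition}
\begin{proof}
Fix $D$ and $v$, and put $\Lambda''=\Lambda''_D$. Near $D$ the isogeny $A''\to A$ is \'etale, and $A''|_D=A^{[l]}$. So $h(A'')$ has order $a=\ord_{D_0}h$ along $D$, which is independent of $l$.

\emph{Step 1: discs transversal to $D$.} Choose an affine neighbourhood $Y$ of the generic point of $D$, with \'etale coordinates $(x_1,\dots,x_k,t)$, such that $D\cap Y=\{t=0\}$. We arrange that $A''$ is an abelian scheme on a projective closure of $Y$, ordinary on $Y\smallsetminus D$. Let $H_0$ be a large multiple of the maximal pole order of a finite set of generators of $\OO(Y)$. This divisor is nef and effective, and $h(A'')\leq a\dv t+H_0$.

By Hensel's lemma, around each $y\in Y(\CC)$ the coordinates have an inverse on the open polydisc of valuative radius $H_0(y)$. On that polydisc $H_0$ is constant. It lies in one residue class of the projective closure, so $A''$ has good reduction on it. The effective divisor $E=\max(\dv t-4H_0,0)$ agrees with $D$ over prime divisors of $S$, and so $\alpha_{v,\Lambda''}(D)=\alpha_{v,\Lambda''}(E)\geq0$.

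Fix $m$, and put $J=\mu_{p^m}(v)$ and $\rho=H_0+2\Delta_m$. Let $\nu$ be a valuation with $\nu(t)>\rho(\nu)$, defining a point $y$. By \ref{disc}, centred at $y$, the group $J$ extends over the disc
$$\{x=x(y),\ \nu(t)>\rho\},$$
and $\rho$ is constant on it. This disc contains a generic point of $D$, where $J$ is multiplicative. Conversely, a generic $\CC$-point of $D$ with a multiplicative specialization of $J$ is the centre of such a disc.

\emph{Step 2: two nef divisors.} Put $\varepsilon=p^{-m}/24$, and let $u=u_{m'}$ with $m'\geq m$. Consider the nef divisors
$$L_0=u+4\varepsilon H_0,\qquad L_1=\max(L_0,\varepsilon\dv t).$$
Since $L_1-L_0\geq\max(\varepsilon E-u,0)$, we have
\begin{equation}\label{low}
L_1^{k+1}-L_0^{k+1}\geq(L_1-L_0)u^k\geq\varepsilon u^kE-u^{k+1}.
\end{equation}
Where $L_1>L_0$, we have $H_0<\nu(t)/4$, and $\Delta_m<\nu(t)/8$ by \eqref{um}. So $\nu(t)>2\rho$ there. On the discs of Step 1, the bound $u\leq u_m$ gives $L_1\leq C_1\varepsilon\nu(t)$, with $C_1$ depending only on $a$ and $p$.

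\emph{Step 3: counting sections.} Let $K'/K_D$ be a finite Galois extension over which $L_0$ and $L_1$ are defined. Let $D'$ run over the prime divisors of $K'$ over $D$ at which $J$ is multiplicative, and let $e'$ be their ramification index. For $f\in K'$, let $\ord f$ be the least order of $f$ along the $D'$, normalized by $\ord t=1$. Let $N$ be large and divisible, put $b=C_1\varepsilon N$, and let $f\in H^0(NL_1)\subset K'$. Then $\ord f\geq-b$.

Suppose $\ord f\geq j$. Consider the characteristic polynomial of $f$ over the field of definition of $J$. On each disc, its $i$-th coefficient is analytic away from $t=0$ and has order at least $ij$ there. Its Gauss valuation at the edge of the disc is at least $-ib\rho$. The Schwarz lemma and the Newton polygon give
\begin{equation}\label{schwarz}
\nu(f)\geq j\,\nu(t)-(j+b)\rho\qquad\text{whenever }\nu(t)>\rho.
\end{equation}
If $j\geq b$, then $\nu(f)\geq0$ where $\nu(t)>2\rho$, and so $f\in H^0(NL_0)$.

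For $-b\leq j<b$, apply the same bounds at the centres of the discs. They show that the leading coefficient of $f$ on $D'$ is a section of $2b\rho|_{D'}$, twisted by a principal $\Q$-divisor depending only on $j$ modulo $\Z$. There are $2be'$ values of $j$. Therefore
$$h^0(NL_1)-h^0(NL_0)\leq\frac{(2b)^{k+1}}{k!}\,e'\sum_{D'}\vol_{D'}(\rho)+o(N^{k+1}),$$
where these volumes are not normalized.

Fix $\nu_0$ in $D$. For a cyclic subgroup $J'$ of order $p^m$ which is multiplicative at $\nu_0$, let $\vol(J')$ be the normalized volume of $H_0+2\Delta(J')$ over $\kappa(D)$. Otherwise put $\vol(J')=0$. Divide the last inequality by $[K':K]$, use \eqref{low}, and let $m'\to\infty$. We get
\begin{equation}\label{up}
\alpha_{v,\Lambda''}(D)\leq\frac{C_2\,p^{-km}}{[K_D:K]}\cdot\big(\text{mean of }\vol(J')\text{ over the conjugates }J'\text{ of }J\text{ over }K_D\big),
\end{equation}
with $C_2$ independent of $l$, $m$ and $v$. If the left side is positive, then for each $m$ the group $\mu_{p^m}(v)$ is multiplicative at some valuation in $D$. Statement (1) follows by compactness.

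\emph{Step 4: averaging.} By \ref{step}, $\vol(J')\leq(2\lambda(A^{[l]}/J')+C_l\lambda(A))^k$ on $D_0$, with $C_l$ independent of $m$. So by \ref{newton}, for $m$ large in terms of $l$,
$$\sum_{J'}\vol(J')\ll p^{m(g-1+k)+l(k-r)}.$$
The vectors of $\Omega$ give $\gg p^{m(g-1)}$ distinct groups $\mu_{p^m}(v)$. Choose one $v$ for each, and average \eqref{up} over them. The mean is $\ll p^{l(k-r)}/[K_D:K]$. There are $[K_D:K]$ classes over $D_0$, which gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{row}}\label{endsec}

Let $R=vV$ be a row, and assume $k=\rk R<d$. We have to show that $\delta(R)=0$. The Galois conjugates of $R$ span $U$, so $k\geq1$.

\begin{lemma}\label{free}
Let $i$ be a place with $\rk(R+U_i)>k$. There is a $B_p$-submodule $V_1\subset V$ containing $v$ such that $\delta(vV_1)=\delta(R)$, and such that $V_1$ does not contain the $\mathfrak p$-part of $V$ for any place $\mathfrak p$ of $F$ above $i$.
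\end{lemma}
\begin{proof}
By generic hyperplane sections we reduce to $d=k+1$. Take $v$ primitive. Let $\Omega$ be a compact open neighbourhood of $v$ such that all $B_pv'$ with $v'\in\Omega$ are Galois conjugate. If the lemma fails for $v$, then it fails for every $v'\in\Omega$. Assume this.

Let $h_i$ be the Hasse divisor of the $i$-part of $A[p^\infty]$. By \ref{norm} and \ref{rank}, $\alpha_{v'}(h_i)\gg1$ on $\Omega$. So $\sum_D\alpha_{v'}(D)\gg1$ uniformly in $l$, where $D$ runs over the classes of the components of $h_i$.

If $\alpha_{v'}(D)>0$, choose $\nu$ in $D$ with $v'\in V_\nu$. The $B_p$-module $V_\nu$ has codimension $r=r_D$. As $h_i(\nu)>0$, it contains no $\mathfrak p$-part above $i$. By assumption $\delta(v'V_\nu)<\delta(v'V)$, that is,
$$\rk(v'V_\nu)\geq j:=\max(0,k-r+1).$$
Put $\Xi=v'\otimes\Lambda'$ and $\Xi_\nu=v'\otimes(\Lambda'\cap V_\nu)$. The lattice $v'\otimes\Lambda''_D$ contains $\Xi$ and $p^{-l}\Xi_\nu$. Hence
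$$\alpha_{v',\Lambda''_D}(h)\gg p^{lj}[\Xi_\nu^j\,\Xi^{k-j}]\gg p^{lj}.$$
The constants are uniform by \ref{rank} (2), since the pairs $(v',V_\nu)$ with $v'\in V_\nu$ form a compact set. By \ref{alpha} (1), $\alpha_{v',\Lambda''_D}(D)\gg p^{l(k-r+1)}\alpha_{v'}(D)$. So the sum in \ref{mass} (2) is $\gg p^l$ on all of $\Omega$, a contradiction.
\end{proof}

By supermodularity there is a smallest subspace $Y\subset R$ with $\delta(Y)=\delta(R)$. It is stable under the Galois stabilizer of $B_pv$. Let $I$ be the set of places with $\rk(R+U_i)=k$. We claim that $Y\subset U_I$.

Let $i\notin I$, and write $V=B_pv\oplus V^\circ$. The $B_p$-span of the image of $Y$ in $R/R^0\cong V^\circ$ is stable under an open subgroup of $\SL_{B_p}(V^\circ)$. So it is a sum of $\mathfrak p$-parts. By \ref{free}, $Y\subset vV_1$. It follows that the $i$-component of $Y$ lies in $R^0$. The lemma also shows that each $\mathfrak p$-part of $V^\circ$ above $i$ is non-zero.

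Let $\xi:B_pv\to V^\circ$ be a $B_p$-linear map supported at $i$, extended by zero on $V^\circ$. It acts on $U$ as a derivation. For small $t\neq0$, the element $\gamma=1+t\xi$ lies in the Galois image. As $t\to0$, the subspace $Y+\gamma Y$ tends in its Grassmannian to $Y\oplus\xi Y\subset R$. By \ref{rank},
$$\delta(Y)=\delta(R)\geq\delta(Y+\gamma Y)\geq2\delta(Y)-\delta(Y\cap\gamma Y)$$
for $t$ small. By minimality $\gamma Y=Y$, and so $\xi Y=0$. The $i$-part of $V^\circ$ is a faithful module, so no non-zero element of $R^0\cap U_i$ is killed by all $\xi$. This proves the claim.

By submodularity, $\rk U_I\leq\rk(R+U_I)=k<d$. So $\delta(U_I)=0$ by \eqref{places}, and $\delta(R)=\delta(Y)=0$.\qed

\section{Geometry of complete subvarieties}

\subsection{Components of the ordinary locus}\label{compsec}

Let $T/\Fb$ be the PEL component of a standard family. We need to know that $T$ reaches the boundary. Since $p$ may be a prime of bad reduction, this does not follow formally from characteristic $0$.

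We first construct a local model to compare with. There are a smooth projective curve $X$, a point $x\in X$, an ordinary abelian variety $A_0$ over $\kappa(X)$ with good reduction at $x$, and a $p$-divisible group $\G_0$ over the integral closure of $\OO_{X,x}$ in $\overline{\kappa(X)}$, with the following properties.
\begin{enumerate}
\item[(a)] Up to isogeny $\G_0$ has a $B_p$-action and a polarization. It is generically ordinary, with cocharacter module $V$.
\item[(b)] Its periods are fixed $\Q_p$-linear combinations of those of $A_0$.
\item[(c)] Over $x$, each $\mathfrak p$-part is isoclinic, of slope different from $0$ and $1$.
\item[(d)] In types I--III, $\G_0$ has an orthogonal summand $\EE[p^\infty]\otimes B$, where $\EE$ is an elliptic curve supersingular at $x$. In type IV, $\G_0$ is defined over $\OO_{X,x}$.
\end{enumerate}

The construction is place by place, on a common cover of the curves used. If $V_i$ has a non-degenerate symmetric form with adjoint involution $*$, take $\EE[p^\infty]\otimes V_i$. In types I--III we choose the form to be the trace form on the summand $B_i$. Two cases remain.

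At a split place in type IV, of signature $(a,b)$, take $(\G_1\times\G_1^\vee)\otimes F_{0,i}$. Here $\G_1$ has dimension $a$ and height $a+b$. It comes from a generically ordinary curve through a basic point of a unitary Shimura variety at a split prime. In type III with $B_i$ split and $n$ odd, we are left with three copies of the simple $B_i$-module. Tensor this simple module with $\bigwedge^2\G_1$, where $(a,b)=(1,3)$. The exterior square is taken on Dieudonn\'e modules, which classify $p$-divisible groups over perfect rings \cite{Lau}.

\begin{lemma}\label{transfer}
Let $T$ be any PEL component with cocharacter module $V$. There are a valued field $\CC\supset\overline{\kappa(X)}$ centred at $x$, and a point of $T(\CC)$ with good reduction, whose $p$-divisible group over $\OO$ is isogenous to $\G_0$ compatibly with all structures.
\end{lemma}
\begin{proof}
Work over $K=\kappa(T\times X)$ with $A\times A_0$, where $A$ is universal on $T$. Let $h$ be its Hasse divisor, and let $\varphi$ be the pull back of the divisor $x$. By (b), the differences between the periods of $A$ and of $\G_0$ are given by a lattice $\Xi$ of $\Z_p$-rank $\dim U=d-1$. Let $N_\varepsilon$ be as in \ref{approx}. Then $N_\varepsilon^d\to0$ by \ref{rank} (3).

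On valuations trivial on $\kappa(X)$ we have $N_\varepsilon\gg h(A)$. So $N_\varepsilon^{d-1}\varphi\gg1$, and for some $a>0$ we have $N_\varepsilon^{d-1}(\varphi-ah)\gg1$. Hence no inequality $\|\Xi\|\gg\varphi-ah$ can hold. So there are valuations with $\varphi=1$, $h\leq1/a$ and $\|\Xi\|\to0$. By (c) and \ref{norm}, the period pairing of $\G_0$ is uniformly non-degenerate at these valuations. So $A$ eventually has no toric part.

Consider the Berkovich space of the Igusa tower over $T\times X$, with the trivial valuation on $\kappa$. The conditions $\varphi=1$, $h\leq1/a$ and good reduction define a compact subset. The $N_\varepsilon$ are continuous on it and satisfy the inequalities of \ref{approx}. So there is a limit point with $\|\Xi\|=0$.

Each period $y$ satisfies $y-p\sigma y\in W^\dagger[1/p]$, and $w_{i+1}(p\sigma y)=pw_i(y)$. So either $y\in W^\dagger[1/p]$ or $\|y\|>0$, and the same holds for differences of periods. Thus the periods of $A$ and $\G_0$ agree at our point. This means that the canonical isomorphism $\theta$ of their isocrystals over $\CC$ is defined over $W^\dagger[1/p]$.

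Over the ring $\mathcal B^+$ of \cite{FF}, Chapter 11, both modules are isomorphic to base changes of their special fibres. Over the Robba ring, slopes are isomorphism invariants, and maps between isoclinic constant modules of the same slope are constant \cite{Ke}. By (c), $\theta$ and its inverse have entries in $\mathcal B^+\cap W^\dagger[1/p]=W(\OO)[1/p]$. So $\theta$ is a quasi-isogeny over $\OO$.
\end{proof}

\begin{proposition}\label{cusp}
The component $T$ is isogenous to a PEL component containing a product $(\EE\otimes\OO_B)\times A_2$, with $\EE$ an ordinary elliptic curve.
\end{proposition}
\begin{proof}
The rational homology of the canonical lift of a closed point of $T$ is a skew-hermitian $B$-module. Under the conditions of \ref{standard} it is isotropic (\cite{Sch}, Chapter 10). So it is the sum of a hyperbolic plane and a module $M_2$.

Take the point given by \ref{transfer}, and let $y$ be its reduction. It is basic. The group of automorphisms of $y[p^\infty]$ with its structures acts on the formal neighbourhood of $y$ in the moduli scheme, and an open subgroup preserves each branch. So twisting our deformation by an automorphism close to $1$ gives another point of $T(\CC)$.

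In types I--III, $y$ is supersingular. Let $Y/\Q$ be the variety of $B$-linear isometric quasi-embeddings $\EE_x\otimes\OO_B\to y$. Over $\overline\Q$ it is a product of symplectic Stiefel varieties, or of copies of $\mathrm{Spin}_{2n}/\mathrm{Spin}_{2n-4}$. So it is homogeneous under a simply connected group, with simply connected semisimple stabilizers. Such a variety satisfies the Hasse principle and weak approximation \cite{Bo}. It has real points by positivity, $\ell$-adic points because of the hyperbolic plane, and a $p$-adic point by (d). Choose a rational point close to the last one. By Serre--Tate theory it lifts to a twist of our deformation, and we are done.

In type IV we first construct a component $T'$ that contains a product. By Witt cancellation, $M_2\otimes\Q_p$ is the sum of $V^\circ$ and its dual. By weak approximation there is a maximal $*$-stable CM algebra $L\subset\End_F(M_2)$ preserving this decomposition. Through $\overline\Q_p\cong\mathbb C$, the decomposition defines a CM type of $L$ with ordinary reduction and with the signature of $M_2$.

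Let $L_0\subset L$ be the totally real subalgebra. By real approximation in the norm one torus of $L_0/F_0$, we can scale the form on $M_2$ by an element of norm one so that it polarizes this CM type. The signature and discriminant do not change, so neither does the isometry class. The reduction $A_2$ of the resulting abelian variety defines $T'$. The Tate modules on $T$ and $T'$ are isometric.

Apply \ref{transfer} to $T'$ as well, and embed the two valued fields in a common one over $\kappa(X)$. Let $y'$ be the second reduction. The basic points $y$ and $y'$ are $F$-linearly isogenous, and all $F$-linear maps between their Tate modules, or between their isocrystals, come from $\Hom_F(y,y')$ (\cite{RZ}, 6.28--6.30). The isometries $y\to y'$ form an everywhere locally trivial torsor under a unitary group. Such groups satisfy the Hasse principle (\cite{Sch}, Chapter 10), and they satisfy weak approximation because they are rational. As before, a rational isometry close to the $p$-adic one lifts to a twisted deformation. So $T$ and $T'$ are isogenous.
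\end{proof}

\subsection{The boundary}

We now prove Theorem \ref{B}. Let $(A,B)$ be standard, complete and of maximal variation, and suppose $d\geq c$. By \ref{row}, every row has rank $c$. By generic hyperplane sections we may assume $d=c$. By \ref{cusp}, we may assume that $T$ contains $(\EE\otimes\OO_B)\times A_2$ for all ordinary $\EE$ and all $A_2$ in a PEL component of dimension $\dim U-c$.

Pass to a finite normal cover of $T$ over which the universal abelian scheme is isogenous to a principally polarized one with level structure. We call the latter $A$ again. Let $\overline T$ be the normalization of the minimal compactification of $\Ag$ in this cover. Our family gives a subvariety $S\subset\overline T$ of dimension $c$, disjoint from the boundary.

Letting $\EE$ degenerate gives a subvariety $\partial$ of the boundary, of codimension $c$ in $\overline T$ and toric rank $\dim_\Q B$. It is a component of the boundary. Indeed, a component containing it is generically ordinary, its torus carries a $B$-action, and so its abelian part has at most $\dim U(V^\circ)$ moduli.

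Cut $\overline T$ by general hypersurfaces of large degree containing $S$. We get an irreducible $\Sigma\supset S$ of dimension $c+1$ which meets $\partial$ in a curve. A general hyperplane section $Z\subset\Sigma$ then has an isolated boundary point $z\in\partial$. We work over $K=\kappa(\Sigma)$.

On a projective toroidal compactification of $\Ag$ there is an effective $\Q$-divisor $\Theta$, supported exactly on the boundary, with $h-\Theta$ ample (\cite{FC}, V.5). Its value at a valuation is a function of the monodromy pairing, homogeneous of degree one. Choose a prime divisor $D$ over $z$ on the normalized strict transform of $Z$. Then $-\Theta$ is ample on $D$. The cocharacters of the torus along $D$ span a free submodule $B_pv\subset V$. Put
$$\Lambda_m=\Lambda+p^{-m}(\Lambda\cap B_pv),\quad A_m=A_{\Lambda_m,\Lambda_m},\quad M=h(A_m),\quad N=M-\Theta(A_m).$$
The variety $A_m$ is principally polarized, and $M$ and $N$ are nef. Let $E$ be the divisor of the ideal of $S$, and put $H=bZ-E$, with $b$ so large that $H\pm E$ are nef. We apply \ref{HI} with $k=c$. Put $P=p^{m(c+c_0)}$.

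Let $\Xi^0$ and $\Xi$ be lattices in $R^0$ and $R$. By \ref{norm},
$$M\asymp p^{2m}\|\Xi^0\|+p^m\|\Xi\|+h.$$
By \ref{rank}, a non-zero product involves $\Xi^0$ at most $c_0$ times, and $\Xi^0$ and $\Xi$ together at most $c$ times. So we can take $s\ll P$ and $t\ll p^{-m}P$, and we have $a_i\ll P$.

Since $S$ is complete, $\Theta(A_m)$ is disjoint from $E$. So all the $e_i$ are equal to $M^cE$. On $S$ every row has rank $c$, and hence every $R^0$ has rank $c_0$. By \ref{rank} and the compactness of the set of rows, $M^cE\gg P$. Now \ref{HI} gives
\begin{equation}\label{small}
a_c-a_0\ll p^{-m/2}P.
\end{equation}

On the other hand, $a_c-a_0\geq b\,\Theta(A_m)N^{c-1}Z$. The free rank one submodules of $V$ form a compact $p$-adic manifold of dimension $c-c_0$. So $\Lambda_m$ is defined on a cover of degree $\ll p^{m(c-c_0)}$. The $p^m$-torsion of the torus extends uniquely to the henselization along $D$. So $D$ lifts to this cover in such a way that near it $A_m$ is obtained from $A$ by dividing by this subgroup, and doing the same on the dual side. This multiplies the monodromy pairing by $p^{2m}$.

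Hence $\Theta(A_m)=p^{2m}\Theta(A)$ near the lift of $D$, and the restriction of $N$ to it is $-p^{2m}\Theta(A)$ plus a nef class. Its contribution alone gives
$$a_c-a_0\gg p^{2mc}p^{-m(c-c_0)}=P.$$
This contradicts \eqref{small} for $m$ large.\qed

\subsection{The dimension formula}

An elementary check gives $\beta(a)+\beta(b)\leq\beta(a+b)$, and
\begin{equation}\label{num}
(e-1)\lfloor n^2/4\rfloor\leq\beta(en),\qquad(e-1)n(n+1)/2\leq\beta(2en).
\end{equation}

\begin{proposition}\label{class}
Let $\kappa=\Fb$. Let $A$ be simple and ordinary, with $\dim U_G>\beta(g)$. Then $A$ is standard for $B=\End(A)_\Q$.
\end{proposition}
\begin{proof}
Let $s$ be the degree of $B$ over $F$. By \ref{mono} (1), $\HH=\bigoplus_\sigma\HH_\sigma^{\oplus s}$ over the embeddings $\sigma$ of $F$. The $\HH_\sigma$ are irreducible under $G$ and pairwise non-isomorphic under $G^a$. By \ref{mono} (2), they all have the same monodromy group. For an embedding $\tau$ of $F_0$, the $\tau$-eigenspace $\HH^\tau$ is symplectic of dimension $2g_0$, where $g=eg_0$.

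Call a simple factor of $G$ \emph{active} if the slope cocharacter is non-trivial in its adjoint group. As there are only two weights, at most one active factor acts on $\HH^\tau$. Let $u_\tau$ be its contribution to $\dim U_G$. Since $\dim U_G\leq\sum u_\tau$, some $\tau$ has $u_\tau>\beta(g_0)$.

The representations with two weights are listed in \cite{Se}. For $\bigwedge^j$ of $\SL_n$ with $2\leq j\leq n-2$, we have $u_\tau=n-1$. For the spin representations of $\mathrm{Spin}_n$ with $n\geq7$, we have $u_\tau=n-2$. In both cases $u_\tau<g_0$, since an orthogonal representation occurs in $\HH^\tau$ with even multiplicity.

So the active factor is $\SL_n$ with $n\geq3$, or $\Sp_{2n}$, or $\SO_{2n}$, acting through its standard representation $\varrho$ and the dual. Accordingly $u_\tau$ is at most $\lfloor n^2/4\rfloor$, $n(n+1)/2$ or $n(n-1)/2$. Write $g_0=nt$. Then $u_\tau>\beta(nt)$ forces $t=1$ for $\SL_n$, $t\leq3$ for $\Sp_{2n}$, and $t=2$, $n\geq5$ for $\SO_{2n}$.

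For $\SL_n$, the algebra $B$ is a CM field. By \eqref{num} there are $e$ distinct active factors. So $A$ is standard of type IV.

For the other two groups, write $\HH_\sigma=\varrho\otimes\varrho'$, with $\varrho'$ irreducible under the remaining factors. Suppose that $F$ is a CM field. Then $t=2$, $s=1$ and $\dim\varrho'=1$. By \eqref{num}, every $\tau$ has an active factor. So the determinant of a Frobenius element on $\HH_\sigma$, divided by the $n$-th power of its similitude factor, has absolute value $1$ at all places. It is a root of unity. By \ref{mono} (3) and connectedness, $\HH_\sigma\cong\HH_{\overline\sigma}$, which is impossible.

So $F=F_0$, and the connected centre of $G^a$ consists of scalars. If $\dim\varrho'=1$, then distinct $\sigma$ give distinct simple factors, and $A$ is standard of type I, II or III.

Otherwise $s=1$, $n\geq5$, and $\varrho'$ is a representation of $\SL_2$, of dimension $3$ for $\Sp_{2n}$ and $2$ for $\SO_{2n}$. For $e\geq2$ we have $en(n+1)/2\leq\beta(3en)$ and $en(n-1)/2\leq\beta(2en)$. So $e=1$, and the factor $\SL_2$ is not active.

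Take a Frobenius element as in \ref{mono} (3), and let $\gamma$ be the value on it of a root of $\SL_2$. Among the ratios of distinct eigenvalues, $\gamma^{\pm1}$ occur more often than any other. So $\gamma+\gamma^{-1}\in\Q$. The number $\gamma$ is a unit away from $p$ and has complex absolute value $1$. It is also a unit at $p$, because $\SL_2$ is not active. So it is a root of unity, contrary to the choice of the Frobenius element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For the upper bound we may specialize to $\kappa=\Fb$. Let $A$ be the geometric generic abelian variety of the subvariety. Its simple factors $A_j$ are ordinary and complete, and $d(A)\leq\sum d(A_j)$. As $\beta$ is superadditive, we may assume that $A$ is simple. After shrinking $K$, it has maximal variation. If $d(A)>\beta(g)$, then $A$ is standard by \ref{mono} (5) and \ref{class}. Theorem \ref{B} gives $d(A)\leq c-1\leq g-1$, a contradiction.

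The examples are those of \cite{GMST}. The boundary of the minimal compactification has codimension $g$. So a general complete intersection of dimension $g-1$ lies in $\Ag$, and it is generically ordinary.

For the other term put $n=\lfloor g/2\rfloor$, and take a quartic CM field in which $p$ splits completely. Take a hermitian space over it with signatures $(\lfloor n/2\rfloor,\lceil n/2\rceil)$ and $(n,0)$. The special fibre of its Shimura variety has dimension $\lfloor n^2/4\rfloor$. It is proper \cite{Lan} and generically ordinary \cite{We}. A finite cover of it maps finitely to $\mathscr A_{2n}$. For $g$ odd, multiply by a fixed ordinary elliptic curve.
\end{proof}

\begin{thebibliography}{GMST}
\bibitem[AHS]{AHS} Asvin G., Q. He, A. N. Shankar, \emph{Just-likely intersections on Hilbert modular surfaces}, arXiv preprint, 2022.
\bibitem[Ax]{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971).
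\bibitem[Bo]{Bo} M. Borovoi, \emph{The Brauer--Manin obstructions for homogeneous spaces with connected or abelian stabilizer}, J. reine angew. Math. 473 (1996).
\bibitem[BH]{BH} P. Br\"and\'en, J. Huh, \emph{Lorentzian polynomials}, Ann. of Math. 192 (2020).
\bibitem[Ch95]{Ch95} C.-L. Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. 121 (1995).
\bibitem[Ch03]{Ch03} C.-L. Chai, \emph{Families of ordinary abelian varieties: canonical coordinates, $p$-adic monodromy, Tate-linear subvarieties and Hecke orbits}, preprint, 2003.
\bibitem[DA20]{DA20} M. D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).
\bibitem[DA23]{DA23} M. D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. 198 (2023).
\bibitem[DvH]{DvH} M. D'Addezio, P. van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.
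\bibitem[dJ]{dJ} A. J. de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. 134 (1998).
\bibitem[EV]{EV} H. Esnault, E. Viehweg, \emph{Chern classes of Gauss--Manin bundles of weight $1$ vanish}, K-Theory 26 (2002).
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem[FF]{FF} L. Fargues, J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).
\bibitem[vdG]{vdG} G. van der Geer, \emph{Cycles on the moduli space of abelian varieties}, in: Moduli of curves and abelian varieties, Vieweg, 1999.
\bibitem[GK]{GK} W. Goldring, J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem[GMST]{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni, J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.
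\bibitem[KS]{KS} N. Katz, P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc., 1999.
\bibitem[Ke]{Ke} K. Kedlaya, \emph{Slope filtrations revisited}, Doc. Math. 10 (2005).
\bibitem[KeSa]{KeSa} S. Keel, L. Sadun, \emph{Oort's conjecture for $A_g\otimes\mathbb C$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[Ko]{Ko} P. Kowalski, \emph{Ax--Schanuel condition in arbitrary characteristic}, J. Inst. Math. Jussieu 18 (2019).
\bibitem[KM]{KM} J. Kramer-Miller, \emph{Slope filtrations of $F$-isocrystals and logarithmic decay}, Math. Res. Lett. 28 (2021).
\bibitem[Lan]{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.
\bibitem[Lau]{Lau} E. Lau, \emph{Smoothness of the truncated display functor}, J. Amer. Math. Soc. 26 (2013).
\bibitem[Oo74]{Oo74} F. Oort, \emph{Subvarieties of moduli spaces}, Invent. Math. 24 (1974).
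\bibitem[Oo01]{Oo01} F. Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in: Moduli of abelian varieties, Birkh\"auser, 2001.
\bibitem[Oo04]{Oo04} F. Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. 17 (2004).
\bibitem[RZ]{RZ} M. Rapoport, Th. Zink, \emph{Period spaces for $p$-divisible groups}, Princeton Univ. Press, 1996.
\bibitem[Sch]{Sch} W. Scharlau, \emph{Quadratic and Hermitian forms}, Springer, 1985.
\bibitem[Se]{Se} J.-P. Serre, \emph{Groupes alg\'ebriques associ\'es aux modules de Hodge--Tate}, Ast\'erisque 65 (1979).
\bibitem[We]{We} T. Wedhorn, \emph{Ordinariness in good reductions of Shimura varieties of PEL-type}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
\bibitem[Zh]{Zh} C. Zhang, \emph{Stratifications and foliations for good reductions of Shimura varieties of Hodge type}, arXiv preprint, 2015.
\end{thebibliography}

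\end{document}
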